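\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cR}{{\cal R}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Long Time Dynamics of Relativistic Bosons:\\ Asymptotic Completeness for Large Data}
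\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of the relativistic Hartree equation with a repulsive Coulomb interaction of arbitrary strength. Every solution with $H^1$ initial data of finite variance approaches a free wave with a logarithmic phase correction. No smallness and no symmetry are assumed. For boson stars (attractive interaction) below the Chandrasekhar limit, the same holds whenever the gravitational energy is $O(1/t)$. In the repulsive case we deduce that the mean field limit of the $N$-body dynamics is uniform in time, once an explicit phase is taken into account. The main tool is a relativistic substitute for the pseudo-conformal law, built from the proper time.
\end{abstract}

\section{Introduction}\label{sec:intro}

The system studied in this paper consists of $N$ relativistic bosons of unit mass, with Hamiltonian
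\begin{equation}\label{eq:ham}
H_N=\sum_{j=1}^N(1-\Delta_j)^{1/2}+\frac{\lambda}{N}\sum_{i<j}^N V(x_i-x_j),\qquad V(x)=\frac1{|x|},
\end{equation}
acting on the symmetric functions in $L^2(\bR^{3N})$. Let $\psi_{N,t}=e^{-itH_N}\ph^{\otimes N}$, where $\ph\in H^1(\bR^3)$ and $\|\ph\|=1$, and let $\gamma^{(k)}_{N,t}$ be its $k$-particle marginal. Elgart and Schlein \cite{ES} proved that, for $\lambda>-4/\pi$ and for fixed $t$ and $k$,
\begin{equation}\label{eq:ES}
\gamma^{(k)}_{N,t}\to|\ph_t\rangle\langle\ph_t|^{\otimes k}\qquad\text{weakly* as } N\to\infty,
\end{equation}
where $\ph_t$ solves the relativistic Hartree equation
\begin{equation}\label{eq:hartree}
i\partial_t\ph_t=(1-\Delta)^{1/2}\ph_t+\lambda\,(V*|\ph_t|^2)\,\ph_t,\qquad \ph_{0}=\ph .
\end{equation}
With $p=-i\nabla$ and $\om=(1+p^2)^{1/2}$, the conserved energy is
\[
E=(\ph_t,\om\ph_t)+\frac\lambda2P(t),\qquad P(t)=\int\rd x\,\rd x'\,\frac{|\ph_t(x)|^2|\ph_t(x')|^2}{|x-x'|}.
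\]
Let $\lambda_{\rm crit}\le-4/\pi$ be the infimum of the couplings for which the energy is bounded below on normalized functions. This is the Chandrasekhar limit \cite{LY}. For $\lambda>\lambda_{\rm crit}$ there is a unique solution in $C(\bR,H^1)$, and its $H^{1/2}$ norm stays bounded \cite{Le}.

Two questions are left open by (\ref{eq:ES}). What does the effective equation predict for large times? And does this prediction describe the $N$-body system if $t\to\infty$ before $N\to\infty$? We answer both for every $\lambda>0$ and every $\ph$ in
\[
\Sigma=\{\ph\in H^1(\bR^3):|x|\ph\in L^2(\bR^3)\}.
\]
Write $v(p)=p/\om(p)$ for the velocity. We prove that there is a state $\ph_+$ such that
\begin{equation}\label{eq:scatt}
\lim_{t\to\infty}\big\|\ph_t-e^{-it\om(p)-i\lambda\Phi_+(v(p))\log t}\,\ph_+\big\|=0,
\qquad \Phi_+(y)=\int\rd q\,\frac{|\wh\ph_+(q)|^2}{|y-v(q)|}.
\end{equation}
This is what we mean by asymptotic completeness. For boson stars, $\lambda_{\rm crit}<\lambda<0$, there are solitary waves, and we prove an alternative: either (\ref{eq:scatt}) holds, or $tP(t)$ is unbounded. For $\lambda>0$ we also show that the position and momentum densities of $\gamma^{(k)}_{N,t}$ converge to their Hartree values uniformly in $t\ge0$.

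\bigskip

Rates for (\ref{eq:ES}) were obtained in \cite{KP,Lee}, and the collapse of the star was treated in \cite{MS}. These estimates deteriorate with time. Bounds which are uniform in time were found for short range interactions, in \cite{DL} and, for relativistic dispersion, in \cite{BDFGL}. They rest on the decay $\|\ph_t\|_\infty\le Ct^{-3/2}$, which is available for weak coupling. For (\ref{eq:hartree}) itself, Pusateri \cite{Pu} proved modified scattering for data which are small in a strong weighted Sobolev norm. Maximal and minimal velocity bounds are studied in \cite{BFG}. We know of no earlier scattering theorem for (\ref{eq:hartree}) which covers large data without symmetry.

For the non-relativistic Coulomb Hartree equation, small solutions were described in \cite{HN}. Large repulsive solutions in $\Sigma$ were described very recently by Xie \cite{X}, whose theorem is the closest predecessor of ours. The large data theory of Schr\"odinger equations in this range starts from the pseudo-conformal law (see \cite{GV,TY}). This exact identity is tied to the quadratic dispersion. Equation (\ref{eq:hartree}) has neither Galilei nor Lorentz invariance, and its interaction is as strong as its kinetic energy at short distances. Our main task is to find a replacement for this law.

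\bigskip

We now describe the method. For a classical particle inside the light cone $|x|<t$, the reverse Schwarz inequality of Minkowski space gives
\begin{equation}\label{eq:mink}
t\om-x\cdot p\ge\sqrt{t^2-x^2},\qquad \frac{\rd}{\rd t}\sqrt{t^2-x^2}\ge\frac1\om ,
\end{equation}
whatever forces act on it. The second inequality expresses the fact that straight world lines maximize the proper time. On the other hand, the virial identity for the Coulomb potential (see \cite{FL}) reads $\frac{\rd}{\rd t}\av{x\cdot p}=E-\av{\om^{-1}}$. Thus, if all particles were classical and inside the cone, the quantity
\[
\cL=tE-\av{x\cdot p}-\av{\sqrt{t^2-x^2}}
\]
would be decreasing, and larger than $\lambda tP(t)/2$.

The obstacle is the region near and outside the cone, where $t\om-x\cdot p$ is not bounded below. Little mass is located there. But the Coulomb force is instantaneous, so that \emph{energy} can be handed outwards faster than light, and nothing prevents a vanishing mass from carrying a finite energy. We deal with this in two steps. First we show that the transfer of energy is bounded by $m(t)^2$, where $m(t)$ is the mass near and outside the cone. Here we use that the transverse kinetic energy alone controls the Coulomb singularity. Then we show that $\int m^2\,\rd t$ is bounded by an arbitrarily \emph{small} multiple of the total decrease of $\cL$, up to a constant. The reason is that a particle near the cone either keeps a large energy forever, which few particles can do, or slows down later and then produces a large decrease of $\cL$. Together the two steps give
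\begin{equation}\label{eq:key}
\sup_{t\ge1}\,tP(t)+\int_1^\infty\rd t\,\Big\|\Big(v(p)-\frac xt\Big)\ph_t\Big\|^2<\infty .
\end{equation}
The usual propagation estimates of scattering theory \cite{DG} have the measure $\rd t/t$ in place of $\rd t$. The quantum corrections to (\ref{eq:mink}) are controlled by the Fefferman--Phong inequality.

To pass from (\ref{eq:key}) to (\ref{eq:scatt}) we follow the idea of Tsutsumi and Yajima \cite{TY}: one first proves weak convergence, and then tests the equation against the solution at an earlier time. This step is the counterpart of the comparison with a frozen field in \cite{X}.

\bigskip

Section \ref{sec:symbols} introduces the observables we work with. Section \ref{sec:main} contains the two main theorems, and the proof of the first one from the results of later sections. The bound (\ref{eq:key}) is proved in Sections \ref{sec:apriori} and \ref{sec:cone}. In Section \ref{sec:profile} we construct the asymptotic profile, and in Section \ref{sec:many} we treat the $N$-body problem. Auxiliary lemmas are postponed to Section \ref{sec:techn}.

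\bigskip

\emph{Notations.} We write $y=x/t$, $\hat x=x/|x|$, $V_{ij}=V(x_i-x_j)$ and $A=\frac12(x\cdot p+p\cdot x)$. The open unit ball of $\bR^3$ is $\bB$. Both $L^2$ norms and operator norms are denoted by $\|\cdot\|$. The Fourier transform is unitary, and $a\simeq b$ means $C^{-1}b\le a\le Cb$. A one-particle operator applied to a function of several particles acts on the first one. We put
\[
\kappa_t(\xi)=\|(v-y)\xi\|+t^{-1}\|\xi\| .
\]
Constants may depend on $\lambda$ and $\ph$, but never on $t$ or $N$. We often use Hardy's inequality, and Kato's inequality $|x|^{-1}\le C|p|$, which holds in dimensions two and three \cite{He}.

\section{Classes of Phase Space Observables}\label{sec:symbols}

Let $R\ge1$, and let $L:\bR^3\to[R,\infty)$ satisfy $|\nabla L|\le1$ and $|\partial^\alpha L|\le C_\alpha L^{1-|\alpha|}$. We set $h=(L(x)\om(p))^{-1}\le R^{-1}$. For a positive function $M(x,p)$, we write $a\in S(M)$ if
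\[
|\partial_x^\alpha\partial_p^{\alpha'}a|\le C_{\alpha,\alpha'}\,M\,L^{-|\alpha|}\,\om^{-|\alpha'|}\qquad\text{for all }\alpha,\alpha'.
\]
We call $M$ a \emph{weight} if $M\in S(M)$ and $M(x,p)\le CM(x',p')(1+|x-x'|+|p-p'|)^C$. These are the Weyl--H\"ormander classes of the metric $L^{-2}\rd x^2+\om^{-2}\rd p^2$. The Weyl quantization of $a$ is $\Op(a)$. For a time dependent symbol we put
\[
\dot a=\partial_ta+v\cdot\nabla_xa .
\]
We need the following facts (\cite[Theorems 18.5.4, 18.6.3, 18.6.8]{Ho}, \cite[Chapter 2]{Ler}). If $M,M'$ are weights, $a\in S(M)$ and $b\in S(M')$, then
\begin{align}
\Op(a)\Op(b)&=\Op\big(ab+\tfrac1{2i}\{a,b\}+r\big), & r&\in S(MM'h^2),\label{eq:comp}\\
\partial_t\Op(a)+i[\om,\Op(a)]&=\Op(\dot a+r), & r&\in S(Mh^2/L).\label{eq:heis}
\end{align}
The Poisson brackets cancel in anticommutators and in products of the form $\Op(a)\Op(b)\Op(a)$. Symbols in $S(1)$ give bounded operators. Finally, the Fefferman--Phong inequality \cite{FP} states that $\Op(a)\ge-C$ if $0\le a\in S(h^{-2})$. All bounds depend only on finitely many of the constants in the above definitions.

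We say that $a\in S(M)$ is \emph{$M$-coercive} if $a\ge cR^2Mh^2$ for some $c>0$ independent of $R$. The next lemma allows us to turn pointwise inequalities into operator inequalities.

\begin{lemma}\label{lm:pos}
Let $M$ be a weight, and let $R$ be large in terms of the constants of $L$ and $M$. Let $b\in S(M)$ and $r\in S(Mh^2)$ be real.
\begin{itemize}
\item[i)] We have $\Op(Mh^2)\ge0$. If $b\le0$, then $\Op(b+r)\le C\Op(Mh^2)$.
\item[ii)] Let $a$ be $M$-coercive, and let $R$ be large also in terms of the constants of $a$. Then $\Op(a)\ge0$ and $\pm\Op(r)\le CR^{-2}\Op(a)$. If $b\le a$, then $\Op(b)\le C\Op(a)$.
\end{itemize}
The constants $C$ depend on the seminorms of $b$ and $r$, but the required size of $R$ does not.
\end{lemma}

\begin{proof}
Let $q=(Mh^2)^{-1/2}$ and $Q=\Op(q)$. Since $S(h^2)\subset R^{-2}S(1)$, (\ref{eq:comp}) gives $Q\Op(Mh^2)Q=1+O(R^{-2})\ge1/2$. Moreover $Q\Op(b+r)Q=\Op(q^2b)+O(1)$. If $b\le0$, this is bounded above by the Fefferman--Phong inequality. Hence i) holds on the range of $Q$. Now $Q\Op(q^{-1})=1+O(R^{-2})$ also on the space with norm $\|\om^n(L(0)^2+x^2)^{n/2}u\|$, for any fixed $n$, and so it is invertible there. If $n$ is so large that all forms involved are continuous, we obtain i) on all Schwartz functions.

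To prove ii), apply i) to $cR^2Mh^2-a\le0$. This gives $(cR^2-C)\Op(Mh^2)\le\Op(a)$. Then apply i) to $\pm r$ and to $b-a$.
\end{proof}

\section{Main Results}\label{sec:main}

\begin{theorem}[Asymptotic Completeness]\label{thm:main}
Let $\ph\in\Sigma$ with $\|\ph\|=1$, and let $\ph_t$ solve (\ref{eq:hartree}). Assume that either
\begin{itemize}
\item[a)] $\lambda>0$, or
\item[b)] $\lambda_{\rm crit}<\lambda<0$ and $\sup_{t\ge1}tP(t)<\infty$.
\end{itemize}
Then (\ref{eq:key}) holds, and there is a unique $\ph_+\in L^2(\bR^3)$ for which (\ref{eq:scatt}) holds. It belongs to $H^{1/2}(\bR^3)$, and $\|\ph_+\|=1$.
\end{theorem}

For the $N$-body system we introduce a phase of Dollard type \cite{Do}. It compares the potential actually felt by the first $k$ particles with the mean field:
\begin{equation}\label{eq:theta}
\vartheta^{(k)}_{N,t}(\bx)=\lambda\,t\,\max(\log t,0)\sum_{i=1}^k\Big(\frac1N\sum_{j>i}V(x_i-x_j)-(V*|\ph_t|^2)(x_i)\Big).
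\end{equation}

\begin{theorem}[Mean Field Limit for All Times]\label{thm:many}
Let $\lambda>0$, let $\ph\in\Sigma$ with $\|\ph\|=1$, and fix $k\ge1$.
\begin{itemize}
\item[i)] Let $\wt\gamma^{(k)}_{N,t}$ be the marginal of $\exp(i\vartheta^{(k)}_{N,t})\psi_{N,t}$ on the first $k$ particles. Then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \tr\Big|\wt\gamma^{(k)}_{N,t}-|\ph_t\rangle\langle\ph_t|^{\otimes k}\Big|=0 .
\]
\item[ii)] The position density and the momentum density of $\gamma^{(k)}_{N,t}$ converge in $L^1(\bR^{3k})$ to $\prod_j|\ph_t(x_j)|^2$ and $\prod_j|\wh\ph_t(p_j)|^2$, uniformly in $t\ge0$.
\item[iii)] The phase in i) cannot be omitted. If $N^{-1}\log t_N\to\infty$, then $\|\gamma^{(1)}_{N,t_N}\|\to0$.
\end{itemize}
\end{theorem}

\emph{Remarks.}
\begin{itemize}
\item[i)] The rate $P(t)\le C/t$ is optimal, because asymptotically all the mass lies in $|x|<t$. Negative times are covered by complex conjugation.
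\item[ii)] By interpolation, (\ref{eq:scatt}) holds in $H^s$ for $s<1/2$. We do not obtain $s=1/2$, a rate of convergence, or pointwise decay. We do not claim that the time scale in Theorem \ref{thm:many} iii) is optimal.
\item[iii)] Condition b) holds for the small solutions of \cite{Pu} and fails for solitary waves. We prove nothing about attractive solutions for which $tP(t)$ is unbounded.
\end{itemize}

Theorem \ref{thm:many} is proved in Section \ref{sec:many}. Here we derive Theorem \ref{thm:main} from the results of the other sections.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. A-priori bounds.} The estimate (\ref{eq:key}) is Theorem \ref{thm:cone}.

\bigskip

\emph{Step 2. Convergence of the profile.} Define an isometry $\cM_t:L^2(\bB)\to L^2(\bR^3)$ by
\[
(\cM_tu)(x)=t^{-3/2}e^{-i\sqrt{t^2-x^2}}\,u(x/t)\quad\text{for }|x|<t,
\]
and $(\cM_tu)(x)=0$ otherwise. We rescale the density and the potential by setting
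\begin{equation}\label{eq:Phi}
\mu_t(y)=t^3|\ph_t(ty)|^2,\qquad \Phi_t=V*\mu_t,\qquad S_t=\lambda\int_1^t\frac{\rd s}s\,\Phi_s .
\end{equation}
By Proposition \ref{prop:profile}, $e^{iS_t}\cM_t^*\ph_t$ converges in $L^2(\bB)$ to a function $W_\infty$ of norm one. In particular $\|\ph_t-\cM_t\cM_t^*\ph_t\|\to0$.

\bigskip

\emph{Step 3. Asymptotics of the phase.} Put $\Phi_+=V*|W_\infty|^2$. By Proposition \ref{prop:phase} we have $\|\Phi_t-\Phi_+\|_{L^2(\bB)}\le Ct^{-1/18}$. Hence $S_t-\lambda\Phi_+\log t$ has a limit $S_\infty$ in $L^2(\bB)$. With $W=e^{-iS_\infty}W_\infty$, dominated convergence gives
\begin{equation}\label{eq:xspace}
\big\|\ph_t-\cM_te^{-i\lambda\Phi_+\log t}W\big\|\to0,\qquad
\big\|\ph_t-\cM_te^{-i\lambda\Phi_t\log t}W\big\|\to0 .
\end{equation}

\bigskip

\emph{Step 4. Return to momentum space.} The Jacobian of $p\mapsto v(p)$ is $\om^{-5}$. Therefore
\begin{equation}\label{eq:U}
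\wh{\cU u}(p)=e^{3\pi i/4}\,\om^{-5/2}\,u(v(p))
\end{equation}
defines a unitary map $\cU:L^2(\bB)\to L^2(\bR^3)$. Let $\ph_+=\cU W$. Then $\Phi_+$ is the function in (\ref{eq:scatt}), and it remains to prove that
\begin{equation}\label{eq:step4}
\big\|(\cM_t-e^{-it\om}\cU)\,e^{-i\lambda\Phi_+\log t}W\big\|\to0 .
\end{equation}
By density we may replace the last factor $W$ by $u\in C_0^\infty(\bB)$. We regularize the potential by
\begin{equation}\label{eq:Veps}
V_\eps(y)=(y^2+\eps^2)^{-1/2},\qquad \|V-V_\eps\|+\|\eps\,\partial_\eps V_\eps\|=C\eps^{1/2},
\end{equation}
where the norms are in $L^2(\bR^3)$. Take $\eps=(\log t)^{-4}$. Replacing $\Phi_+$ by $V_\eps*|W|^2$ produces an error $C\|u\|_\infty/\log t$. After this replacement the $H^2$ norm of the function is bounded by a power of $\log t$, and (\ref{eq:step4}) follows from Lemma \ref{lm:wave} ii).

Finally, (\ref{eq:scatt}) implies that $|\wh\ph_t|\to|\wh\ph_+|$ in $L^2$. This determines $\Phi_+$, and then $\ph_+$. It also gives $\ph_+\in H^{1/2}$, by Fatou's lemma.
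\end{proof}

\section{A--Priori Estimates}\label{sec:apriori}

In this section we treat two cases at once:
\begin{itemize}
\item[(H)] $\Psi_t=\ph_t\otimes\ph_t$ and $\lambda_*=\lambda$, under the assumptions of Theorem \ref{thm:main};
\item[(N)] $\Psi_t=\psi_{N,t}$ and $\lambda_*=\lambda(N-1)/N$, with $\lambda>0$, $N\ge2$ and $\ph\in\Sigma$.
\end{itemize}
We write $\av B=(\Psi_t,B\Psi_t)$ for an operator $B$, and $\av a=\av{\Op(a)}$ for a symbol $a$. If $B$ is a one-particle operator and $F$ is a function of $t,x_1,x_2$, then in both cases
\begin{equation}\label{eq:hier}
\frac{\rd}{\rd t}\av B=\av{\partial_tB+i[\om_1+\lambda_*V_{12},B]},\qquad
\frac{\rd}{\rd t}\av F=\av{\partial_tF+i[\om_1+\om_2,F]}.
\end{equation}
The energy per particle $E=\av\om+\frac12\lambda_*\av{V_{12}}$ is conserved, and $\av\om\le C$.

The function $\Psi_t$ is continuous in $H^1$; in case (N) see Lemma \ref{lm:domain}. Since $[\om,x]$ is bounded, $x\Psi_t$ is continuous in $L^2$. This justifies the computations below. One first cuts off the growing coefficients at $|x|\sim n$, integrates in time, and lets $n\to\infty$ in the final identity. All terms of that identity are continuous forms on the space of $H^1$ functions with finite variance.

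The result of this section is a first, non-optimal, propagation estimate.

\begin{proposition}\label{prop:weak}
In both cases $\int_1^T\rd t\,\kappa_t(\Psi_t)^2\le CT^{5/6}$ for all $T\ge1$.
\end{proposition}

Let $R$ be a large constant. \emph{In this section and the next we shift the time, so that the initial data are given at $t_0=4R$.}

We first construct a smooth distance to the cone. Let $\varrho$ be smooth, even, convex and constant near $0$, with $\varrho(s)=|s|$ for $|s|\ge1/2$. We put
\[
d=t-t\varrho(|x|/t),\qquad L=(R^2+d^2)^{1/2},
\]
and we use the classes of Section \ref{sec:symbols} with this $L$. Thus $d=t-|x|$ if $|x|\ge t/2$, and $t/2\le d\le t$ otherwise. Convexity gives $\varrho-s\varrho'\le(1-\varrho')/2$ for $s\ge0$. Hence
\begin{equation}\label{eq:ddot}
\dot d\ \ge\ \tfrac12(1-\varrho'\,\hat x\cdot v)\ \ge\ \tfrac14(1-\hat x\cdot v)\ =\ \tfrac18\big(|v-\hat x|^2+\om^{-2}\big).
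\end{equation}
We call $\{d\ge R\}$ the \emph{interior} and $\{d<R\}$ the \emph{exterior}.

Fix a smooth $\zeta>0$ with $\zeta'>0$, such that $\zeta(s)=s$ for $s\ge1$ and $\zeta(s)=1/|s|$ for $s\le-2$. Define
\[
g=R\,\zeta(-d/R),\qquad \beta=\zeta'(-d/R)^{1/2},\qquad f=\Big((t+|x|)\,R\,\zeta\Big(\frac{t-|x|}R\Big)\Big)^{1/2},
\]
and $\sigma=f/t$, $w=1+f/L$. The function $f$ is a smooth positive extension of the proper time $\sqrt{t^2-x^2}$, while $g$ and $\beta$ are weights concentrated near and outside the cone. We have
\begin{equation}\label{eq:gbeta}
\beta\simeq(1+d_+/R)^{-1},\qquad g\simeq\beta^2L,\qquad \dot g=-\beta^2\dot d,\qquad \beta(x)\le C\beta(z)(1+|x-z|).
\end{equation}
The functions $g,\beta,f,w$ are weights, and $\dot d\in S(1)$, $\dot f\in S(f/L)$. The constants are independent of $R$ and of $t\ge4R$. This follows from $|\zeta^{(j)}(s)|\le C_j\zeta(s)(1+|s|)^{-j}$, the same bound for $\zeta'$, the homogeneity of $d$, and $L\le2(t+|x|)$.

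In the interior,
\begin{equation}\label{eq:int}
\sigma=\sqrt{1-y^2},\qquad w\simeq\sigma^{-1},\qquad
\dot f=\frac{1-y\cdot v}{\sigma}=\frac1\om+\frac{|v-y|^2+(\om^{-1}-\sigma)^2}{2\sigma}.
\end{equation}
In the exterior, since $\zeta'(d/R)/\zeta(d/R)\simeq R/L$,
\begin{equation}\label{eq:ext}
\sigma^2\le \frac{CR}t,\qquad \beta\simeq1,\qquad
\dot f=\frac f2\Big(\frac{1+\hat x\cdot v}{t+|x|}+\frac{\zeta'(d/R)}{R\,\zeta(d/R)}(1-\hat x\cdot v)\Big)\ge\frac{cf}{L\om^2}.
\end{equation}
Choose $C_0\ge1$ such that $C_0\beta^2\ge2$ in the exterior. With a further constant $C_1$ we define
\[
\cD=\dot f-\om^{-1}+C_0\beta^2\om^{-1},\qquad \cN=\beta^2\om\,\dot d,\qquad \Lambda=t\om-x\cdot p-f+C_1g\om ,
\]
and we put $r_*=(x^2+f^2)^{1/2}\simeq t+|x|$. The next lemma is the precise form of (\ref{eq:mink}).

\begin{lemma}\label{lm:coercive}
For every weight $M$, the symbol $M\dot d$ is $M$-coercive, also if $L$ is replaced by the constant $R$. The symbol $\cD$ is $w$-coercive. For a suitable $C_1$, independent of $R$, the symbol $\Lambda$ is $r_*\om$-coercive.
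\end{lemma}

\begin{proof}
The first claim follows from (\ref{eq:ddot}) and $Rh\le\om^{-1}$.

In the exterior, $\cD\ge\dot f+\om^{-1}\ge cw\om^{-2}$. In the interior, $R^2wh^2\simeq\beta^2\sigma^{-1}\om^{-2}$. If $\om^{-1}\le2\sigma$, the last expression is at most $2\beta^2\om^{-1}$. Otherwise it is at most $C\sigma^{-1}(\om^{-1}-\sigma)^2$. Both are bounded by $C\cD$, by (\ref{eq:int}).

In the interior $r_*=t$. In the exterior $r_*^2-t^2=(t+|x|)(R\zeta(d/R)-d)$. Hence $|r_*-t|\le Cg$ everywhere. For large $C_1$ we get
\[
\Lambda\ \ge\ r_*\om-x\cdot p-f+g\om\ \ge\ \tfrac12r_*\om\,(\om^{-1}-f/r_*)^2+g\om .
\]
Since $f^2/r_*\le CL$ and $R^2/L\le Cg$, we conclude that
\[
R^2r_*\om h^2\le2r_*\om\,(\om^{-1}-f/r_*)^2+2\,\frac{R^2}{L^2}\frac{f^2}{r_*}\,\om\le C\Lambda .\qedhere
\]
\end{proof}

Below, Lemma \ref{lm:pos} is applied with finitely many weights and coercive symbols. In each of the next three lemmas, a remainder $r$ from (\ref{eq:heis}), whose seminorms are independent of $R$, is absorbed by means of the factor $R^{-2}$ in Lemma \ref{lm:pos} ii). We fix $R$ so large that all this is possible. The other constants may depend on $R$.

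\begin{lemma}[Mass Near the Cone]\label{lm:mass}
We have $\av{g^2}\le C$ and $\int_{t_0}^\infty\rd t\,\big(\av{\beta^2\dot d}+\av{\beta^2}^3\big)\le C$.
\end{lemma}

\begin{proof}
The interaction commutes with $g$. For $j=1,2$, (\ref{eq:heis}) and (\ref{eq:gbeta}) give, with $r\in S(g^{j-1}\beta^2h^2)$,
\[
\frac{\rd}{\rd t}\av{g^j}=-j\av{g^{j-1}\beta^2\dot d}+\av r\le-\tfrac12\av{g^{j-1}\beta^2\dot d}\le0 .
\]
This proves the first two bounds. By H\"older's inequality, (\ref{eq:ddot}) and Lemma \ref{lm:pos} ii),
\[
\av{\beta^2}^3=\|\beta\Psi_t\|^6\le\|\om^{-1}\beta\Psi_t\|^2\,\|\om^{1/2}\beta\Psi_t\|^4\le C\av{\beta^2\dot d}.\qedhere
\]
\end{proof}

Next we consider the weighted energy and the interaction of the particles near the cone,
\[
\cG=\tfrac12\av{g\om+\om g}+\tfrac12\lambda_*\av{g_1V_{12}},\qquad I=\av{\beta_1\beta_2(1+V_{12})}.
\]
Here $g_j=g(t,x_j)$, and similarly for $\beta_j$. The operators $\frac12(g\om+\om g)$, $g^{1/2}\om g^{1/2}$ and $\Op(g\om)$ differ by bounded operators, because $g\om h^2\le C$. If $\lambda<0$ we are in case (H), and $\av{g_1V_{12}}\le C\av g\av\om\le C$. Thus in all cases
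\begin{equation}\label{eq:Glow}
\cG\ge\av{\Op(g\om)}-C,\qquad \cG\ge-C .
\end{equation}

\begin{lemma}[Energy Near the Cone]\label{lm:energy}
We have $\frac{\rd}{\rd t}\cG\le-\frac12\av\cN+CI$.
\end{lemma}

\begin{proof}
We use (\ref{eq:hier}). The terms without $\lambda_*$ equal $-\av\cN+\av r$ with $r\in S(\beta^2\om h^2)$, and this is at most $-\frac12\av\cN$. Write $V=V_{12}$, $\om=\om_1$ and $G=g_1-g_2$. By the symmetry of $\Psi_t$, the other terms are $\lambda_*/2$ times the expectation of
\[
(\partial_tg_1)V+i[V,g_1\om+\om g_1]+i[\om,(g_1+g_2)V]=(\partial_tg_1)V+i\,(V\om G-G\om V).
\]
Note that the Coulomb force now appears only in combination with $G$, which vanishes at $x_1=x_2$. Let $\wt V=1+V$. By (\ref{eq:gbeta}),
\begin{equation}\label{eq:bV}
\beta_1V\le C\beta_2\wt V .
\end{equation}
Hence $|\partial_tg_1|V\le C\beta_1\beta_2\wt V$. For the other term we write
\[
V\om G-G\om V=V[\om,g_1]+[\om,g_1]V-[\om,VG].
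\]
We fix all variables except $x_1$ and apply Lemma \ref{lm:comm} with $z=x_2$. By density it is enough to consider functions $u(x_1)$ in $C_0^\infty(\bR^3\setminus\{z\})$.

Since $|\nabla g|\le\beta^2$, the lemma applies to $a=g$ with $w_1=\beta^{3/2}\wt V^{-1/2}$ and $w_2=\beta^{1/2}\wt V^{1/2}$. With (\ref{eq:bV}) we obtain
\[
|(Vu,[\om,g]u)|\le C\|w_1Vu\|\,\|w_2u\|\le C\beta_2\,(u,\beta_1\wt Vu).
\]
Moreover $|G|V\le C\max(\beta_1,\beta_2)^2\le C\beta_1\beta_2(1+|x_1-x_2|)$. This gives $|\nabla_1(VG)|\le C\beta_1\beta_2\wt V$. The lemma, with $w_1=w_2=\beta^{1/2}\wt V^{1/2}$, yields the same bound for $(u,[\om,VG]u)$. Integrating over the other variables we get $CI$.
\end{proof}

We now come to the substitute for the pseudo-conformal law. Let
\[
J(T)=\int_{t_0}^T\rd t\,\big(\av\cD+\av\cN\big).
\]
Both terms of the integrand are non-negative, by Lemmas \ref{lm:pos} and \ref{lm:coercive}.

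\begin{lemma}[Proper Time Inequality]\label{lm:proper}
For $T\ge t_0$ we have $T\av{V_{12}}+J(T)\le C+C\int_{t_0}^T\rd t\,I$.
\end{lemma}

\begin{proof}
We have $i[\om,A]=\om-\om^{-1}$. By symmetry and by the homogeneity of $V$, also $\av{i[V_{12},A]}=\frac12\av{V_{12}}$. Thus $\frac{\rd}{\rd t}\av A=E-\av{\om^{-1}}$. Let $\cL=tE-\av A-\av f$. With a remainder $r\in S(wh^2)$, and using $\beta^2\om^{-1}\le8\cN$, we find
\[
\frac{\rd}{\rd t}\cL=-\av\cD+C_0\av{\beta^2\om^{-1}}+\av r\le-\tfrac12\av\cD+C\av\cN .
\]
By Lemma \ref{lm:energy} there is a constant $K\ge C_1$ such that
\[
\frac{\rd}{\rd t}(\cL+K\cG)\le-\tfrac12\big(\av\cD+\av\cN\big)+CI .
\]
On the other hand, $\av\Lambda\ge0$ and (\ref{eq:Glow}) give
\[
\cL+K\cG=\tfrac12\lambda_*t\av{V_{12}}+\av\Lambda-C_1\av{\Op(g\om)}+K\cG\ \ge\ \tfrac12\lambda_*t\av{V_{12}}-C .
\]
At $t=t_0$ the left side is bounded uniformly in $N$, since $\ph\in\Sigma$. This proves the lemma for $\lambda>0$. For $\lambda<0$ we use in addition that $t\av{V_{12}}$ is bounded by assumption.
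\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Kato's inequality gives $I\le C\av{\beta_1\om_2}$. We claim that this is at most $C\av{\beta^2}^{1/2}$. In case (H) the claim is clear. In case (N), the positivity of the interaction yields
\[
(N-1)\av{\beta_1\om_2}\le\text{Re}\,(\beta_1\Psi_t,H_N\Psi_t)-\text{Re}\,(\beta_1\Psi_t,\om_1\Psi_t)\le\av{\beta^2}^{1/2}\,\|H_N\ph^{\otimes N}\|+C\av\beta .
\]
Here we used that $\frac12(\beta\om+\om\beta)=\beta^{1/2}(\om+O(1))\beta^{1/2}$. By Hardy's inequality $\|H_N\ph^{\otimes N}\|\le CN$, and the claim follows. Lemmas \ref{lm:mass} and \ref{lm:proper} and H\"older's inequality now give
\begin{equation}\label{eq:J56}
J(T)\le CT^{5/6}.
\end{equation}
By (\ref{eq:int}) in the interior and by (\ref{eq:ddot}) in the exterior, we have $|v-y|^2\le C(\cD+\beta^2\dot d+g^2/t^2)$. We apply Lemma \ref{lm:pos} i) with $M=w+g^2/t^2$. Since $\av{Mh^2}\le C\av\cD+Ct^{-2}$ and $\av{g^2}\le C$, we get
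\begin{equation}\label{eq:kappaD}
\kappa_t(\Psi_t)^2\le C\big(\av\cD+\av{\beta^2\dot d}+t^{-2}\big).
\end{equation}
This proves the proposition in the shifted time. Since $\|x\Psi_t\|\le Ct$, undoing the shift changes $\kappa_t(\Psi_t)$ only by $O(1/t)$.
\end{proof}

\section{Control of the region near the light cone}\label{sec:cone}

For the Hartree equation we can remove the factor $T^{5/6}$.

\begin{theorem}\label{thm:cone}
In case (H), $J(T)$ is bounded and (\ref{eq:key}) holds.
\end{theorem}

Throughout this section we are in case (H). We write $m(t)=\av\beta$ for the mass near and outside the cone.

\begin{lemma}\label{lm:transverse}
We have $I\le Cm^2+Cm\,(\av\cN^{1/2}+t^{-1})$. Consequently
\begin{equation}\label{eq:Jm}
T\av{V_{12}}+J(T)\le C+C\int_{t_0}^T\rd t\,m(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Pairs with $|x_1-x_2|\ge1$ contribute at most $2m^2$ to $I$. Fix a real $\chi\in C_0^\infty(\bR^3)$ which equals one on $\bB$, and put $u_z=\beta(z)\chi(\cdot-z)\ph_t$. The remaining pairs contribute at most $Cm\sup_{z\ne0}(u_z,V(\cdot-z)u_z)$.

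Let $p_\perp$ be the component of $p$ orthogonal to $\hat z$. Then $p_\perp^2\le2\om(\om-\hat z\cdot p)$. We use Kato's inequality in the planes orthogonal to $\hat z$, and obtain
\[
(u_z,V(\cdot-z)u_z)\le C(u_z,|p_\perp|u_z)\le C(u_z,\om u_z)^{1/2}\,(u_z,(\om-\hat z\cdot p)u_z)^{1/2}.
\]
The first factor is bounded. For the second we use the calculus with constant $L=R$. In this calculus $\beta(z)\chi(\cdot-z)\in S(\beta)$, uniformly in $z$. Hence
\[
(u_z,(\om-\hat z\cdot p)u_z)=\av{b+r},\qquad b=\tfrac12\beta(z)^2\chi(x-z)^2\,\om\,\big(|v-\hat z|^2+\om^{-2}\big),
\]
with $b\in S(\beta^2\om)$ and $r\in S(\beta^2\om h^2)$. On the support of $b$, either $\varrho'(|x|/t)=0$ and $\dot d\ge1/2$, or $|\hat x-\hat z|\le C/t$. By (\ref{eq:ddot}) it follows that $b-Ct^{-2}\beta^2\om\le C\cN$. Lemma \ref{lm:pos} ii) gives $\av{b+r}\le C\av\cN+Ct^{-2}$, which proves the first claim. We insert it in Lemma \ref{lm:proper} and absorb $\av\cN$ in $J$.
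\end{proof}

The next lemma bounds $m(t)$ by the \emph{future} values of $\av\cD$. Let
\[
\overline D(t)=\int_t^\infty\frac{\rd s}s\,\Big(\frac st\Big)^{1/12}\av\cD_s ,
\]
where the subscript indicates the time. By (\ref{eq:J56}) we have $\overline D(t)\le Ct^{-1/6}$.

\begin{lemma}\label{lm:future}
There is a non-increasing function $\Theta\ge0$ with $\int_1^\infty\Theta(\Gamma)\,\rd\Gamma<\infty$ such that
\[
m(t)\le C\,\Theta(\Gamma)+C\,\Gamma\,\overline D(t)\qquad\text{for all } t\ge t_0\text{ and }1\le\Gamma\le\sqrt t .
\]
\end{lemma}

\begin{proof}
Let $F=(1+\Gamma\sigma)^{-2}$. Since $t\sigma^2\le C(1+d_+)$ and $\Gamma\le\sqrt t$, we have $\beta\le CF$ at time $t$. We follow $\av F_s$ for $s\ge t$, keeping $\Gamma$ fixed. Uniformly in $\Gamma$ we have $1-F\in S(\Gamma\sigma)$. So the remainder in (\ref{eq:heis}) belongs to $\Gamma s^{-1}S(wh^2)$, and its expectation is bounded by $C\Gamma s^{-1}\av\cD$. The main term is
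\[
\dot F=-\frac{2\Gamma}s\,\frac{\dot f-\sigma}{(1+\Gamma\sigma)^3}.
\]
In the exterior $\dot f\le\cD$. In the interior, (\ref{eq:int}) gives $\dot f-\sigma\le\cD+(2\sigma\cD)^{1/2}$. Hence, for $0<\eta\le1$,
\[
b:=\frac\eta2\,\frac{\dot f-\sigma-\eta\sigma}{(1+\Gamma\sigma)^3}\le\cD .
\]
Since $b\in S(w)$ uniformly in $\Gamma$ and $\eta$, Lemma \ref{lm:pos} ii) implies
\[
\frac{\rd}{\rd s}\av F_s\ge-\frac{2\eta}s\av F_s-\frac{C\,\Gamma}{\eta s}\av\cD_s .
\]
We choose $\eta=(t/s)^{1/12}$, so that $\int_t^\infty\eta\,\rd s/s=12$. Gronwall's lemma gives
\begin{equation}\label{eq:mF}
m(t)\le C\av F_s+C\,\Gamma\,\overline D(t)\qquad\text{for all }s\ge t .
\end{equation}

By (\ref{eq:J56}) there is a sequence $s_n\to\infty$ with $\av\cD_{s_n}\to0$. We define
\[
\Theta(\Gamma)=\liminf_{n\to\infty}\ \av{(1+\Gamma/\om)^{-2}}_{s_n}.
\]
This function is non-increasing. Since $\int_0^\infty(1+\Gamma/\om)^{-2}\rd\Gamma=\om$, Fatou's lemma bounds its integral by $\sup_s\av\om_s<\infty$. By (\ref{eq:int}) and (\ref{eq:ext}), at time $s$,
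\[
F\le2(1+\Gamma/\om)^{-2}+2\Gamma^2(\sigma-\om^{-1})^2\le2(1+\Gamma/\om)^{-2}+C\Gamma^2(\cD+s^{-1}).
\]
For fixed $\Gamma$, Lemma \ref{lm:pos} ii) now shows that $\liminf_n\av F_{s_n}\le2\Theta(\Gamma)$. We insert this in (\ref{eq:mF}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Since $\Theta$ is monotone and integrable, $\Gamma\Theta(\Gamma)\to0$ as $\Gamma\to\infty$. This is the source of the small constant we need. Given $\delta>0$, we take
\[
\Gamma=\min\big(\sqrt t,\ \delta\,\overline D(t)^{-1/2}\big)
\]
in Lemma \ref{lm:future}. This number tends to infinity with $t$, so that $\Theta(\Gamma)\le\delta^2/\Gamma$ for large $t$. For such $t$ we get
\[
m(t)^2\le C\delta^2\,\overline D(t)+C\,\Theta(\sqrt t)^2 .
\]
The last term is integrable, because $\int_1^\infty\Theta(\sqrt t)^2\rd t=2\int_1^\infty\Gamma\,\Theta(\Gamma)^2\rd\Gamma<\infty$. By Fubini's theorem,
\[
\int_{t_0}^T\rd t\,\overline D(t)\le C\int_{t_0}^\infty\rd s\,\min(1,T/s)^{11/12}\av\cD_s\le C\sum_{j\ge0}2^{-11j/12}J(2^jT).
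\]
Thus (\ref{eq:Jm}) becomes
\begin{equation}\label{eq:close}
T\av{V_{12}}+J(T)\le C_\delta+C\delta^2\sum_{j\ge0}2^{-11j/12}J(2^jT),
\end{equation}
where $C$ does not depend on $\delta$. Let $J^*(T)=\sup_{i\ge0}2^{-5i/6}J(2^iT)$, which is finite by (\ref{eq:J56}). Applying (\ref{eq:close}) at the times $2^iT$, we find
\[
J^*(T)\le C_\delta+C\delta^2J^*(T)\sum_{j\ge0}2^{-j/12}.
\]
For small $\delta$ this gives $J(T)\le J^*(T)\le2C_\delta$ for all $T$. Then (\ref{eq:close}) bounds $tP(t)$. The integral in (\ref{eq:key}) is finite by (\ref{eq:kappaD}) and Lemma \ref{lm:mass}.
\end{proof}

\section{Convergence of the profile}\label{sec:profile}

We return to the original time, and we use the notation of Section \ref{sec:main}. With $\kappa(t)=\kappa_t(\ph_t)$, the bound (\ref{eq:key}) says that
\begin{equation}\label{eq:input}
\|\nabla\Phi_t\|^2=4\pi tP(t)\le C,\qquad \int_1^\infty\rd t\,\kappa(t)^2<\infty .
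\end{equation}

\begin{proposition}\label{prop:profile}
Let $u_t=\cM_t^*\ph_t$ and $W_t=e^{iS_t}u_t$. As $t\to\infty$, $W_t$ converges in $L^2(\bB)$ to a function $W_\infty$ with $\|W_\infty\|=1$.
\end{proposition}

\begin{proof}
Let $\xi\in H^1\cap L^\infty$ be supported in a compact set $K\subset\bB$. We differentiate $(\xi,W_t)=(\cM_te^{-iS_t}\xi,\ph_t)$. Since $(V*|\ph_t|^2)(x)=t^{-1}\Phi_t(x/t)$, the derivative of $S_t$ cancels the potential. Lemma \ref{lm:wave} i) bounds what is left:
\begin{equation}\label{eq:weak}
\Big|\frac{\rd}{\rd t}(\xi,W_t)\Big|\le C_K\,\frac{\kappa(t)}t\,\|e^{-iS_t}\xi\|_{H^1}.
\end{equation}
By (\ref{eq:input}) we have $\|\nabla(S_t-S_s)\|\le C\log(t/s)$ for $t\ge s\ge1$. So the right side of (\ref{eq:weak}) is integrable. Hence $W_t$ has a weak limit $W_\infty$. As $\|W_t\|\le1$, it suffices to prove that $\|W_\infty\|\ge1$.

By (\ref{eq:input}) there is a sequence of times $s\to\infty$ along which $s\kappa(s)^2\to0$. All limits below are taken along this sequence. Fix $\chi\in C_0^\infty(\bB)$ with $0\le\chi\le1$. We want to use $\chi W_s$ as a test function, and to this end we regularize and truncate it.

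Let $0\le j\in C_0^\infty(\bR^3)$ have integral one, let $j_s=s^3j(s\,\cdot)$, and put $u'=j_s*(\chi u_s)$. For large $s$, this function is supported in a fixed compact subset of $\bB$. Lemma \ref{lm:wave} iii) and Plancherel's theorem give
\[
\|u'-\chi u_s\|\le C\kappa(s),\qquad \|\nabla u'\|\le Cs\kappa(s)=o(\sqrt s).
\]
By Jensen's inequality, $4\pi|u'|^2\le4\pi j_s*\mu_s=-\Delta(j_s*\Phi_s)$. As in an inequality of Lions \cite{Li}, we multiply by $|u'|$ and integrate by parts:
\[
4\pi\int|u'|^3\le\|\nabla u'\|\,\|\nabla\Phi_s\|=o(\sqrt s).
\]
Let $u''=u'\min(1,\sqrt s/|u'|)$. Then
\[
|u''|\le\sqrt s,\qquad\|\nabla u''\|\le\|\nabla u'\|,\qquad \|u''-u'\|^2\le s^{-1/2}\int|u'|^3\to0 .
\]
So $\xi=e^{iS_s}u''$ satisfies $\|\xi-\chi W_s\|\to0$, and $\|e^{-iS_t}\xi\|_{H^1}\le C\sqrt s\,(1+\log(t/s))$ for $t\ge s$. We integrate (\ref{eq:weak}) from $s$ to infinity and use the Schwarz inequality:
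\[
|(\xi,W_\infty-W_s)|^2\le C\int_s^\infty\rd t\,\kappa(t)^2\ \int_s^\infty\rd t\,\frac s{t^2}\Big(1+\log\frac ts\Big)^2\le C\int_s^\infty\rd t\,\kappa(t)^2\to0 .
\]
Together with the weak convergence and Lemma \ref{lm:elem} ii), this shows that
\[
(\chi W_\infty,W_\infty)=\lim_s\,(\chi W_s,W_s)=\lim_s\,(\ph_s,\chi(x/s)\ph_s)=\lim_s\,(\ph_s,\chi(v)\ph_s).
\]
Given $\Gamma$, we can choose $\chi$ such that $\chi(v(p))=1$ for $\om(p)\le\Gamma$. The last limit is then at least $1-C/\Gamma$, because the kinetic energy is bounded. Hence $\|W_\infty\|\ge1$.
\end{proof}

\begin{proposition}\label{prop:phase}
With $\Phi_+=V*|W_\infty|^2$, we have $\|\Phi_t-\Phi_+\|_{L^2(\bB)}\le Ct^{-1/18}$ for $t\ge1$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:profile}, $\mu_t\to|W_\infty|^2$ in $L^1(\bR^3)$. For fixed $z$ and $\eps\le1$, we apply Lemma \ref{lm:elem} i) to $a=V_\eps(z-\cdot)$. This gives
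\[
\Big|\frac{\rd}{\rd t}(V_\eps*\mu_t)(z)\Big|\le\frac1t\big|\big((v-y)\ph_t,\nabla a(y)\ph_t\big)\big|+\frac C{t^2}\|\Delta a\|_{H^2}\le C\eps^{-4}\,\frac{\kappa(t)}t .
\]
We integrate from $t$ to infinity. By (\ref{eq:input}) and (\ref{eq:Veps}) we get $\|\Phi_t-\Phi_+\|_{L^2(\bB)}\le C\eps^{1/2}+C\eps^{-4}t^{-1/2}$. Now take $\eps=t^{-1/9}$.
\end{proof}

\section{Uniformity in time of the mean field limit}\label{sec:many}

In this section we prove Theorem \ref{thm:many}. We fix $k$, and we write $\vartheta=\vartheta^{(k)}_{N,t}$, $\bx_k=(x_1,\dots,x_k)$, $\bx'=(x_{k+1},\dots,x_N)$ and $\by=\bx/t$. Let
\[
U(\by)=\frac1N\sum_{i\le k}\sum_{j>i}V(y_i-y_j).
\]
For $t\ge3$ we define $U_t$ in the same way, with $V$ replaced by $V_\eps$ and $\eps=(\log t)^{-4}$. For a normalized $u\in C_0^\infty(\bB)$ we set
\[
\xi_t(\by)=e^{-i\lambda U_t(\by)\log t}\prod_{i\le k}u(y_i),\qquad
\Xi_t(\bx)=e^{-i\lambda U_t(\bx/t)\log t}\prod_{i\le k}(\cM_tu)(x_i).
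\]
Thus $\Xi_t$ is an outgoing wave for the first $k$ particles, in the field of the actual positions of all the others. The map $\Pi_t\phi=\Xi_t(\bx)\phi(\bx')$ is an isometry from $L^2(\bR^{3(N-k)})$ to $L^2(\bR^{3N})$.

\begin{proposition}\label{prop:Pi}
There is a constant $C$, depending on $u$ and $k$ but not on $N$, such that
\[
\Big|\,\|\Pi_t^*\psi_{N,t}\|-\|\Pi_T^*\psi_{N,T}\|\,\Big|\le\frac C{\log T}\qquad\text{for all }t\ge T\ge3 .
\]
\end{proposition}

\begin{proof}
Write $H_N=H'+\sum_{i\le k}\om_i+\lambda t^{-1}U(\by)$, where $H'$ acts only on $\bx'$. Let $\cR=H_N\Pi_t-\Pi_tH'-i\partial_t\Pi_t$. Then $(i\partial_t-H')\Pi_t^*\psi_{N,t}=\cR^*\psi_{N,t}$, and so it suffices to bound $\int_T^\infty\|\cR^*\psi_{N,t}\|\,\rd t$. A direct computation gives
\[
\cR\phi=(e_1+e_2)\,\phi+\sum_{j>k}\big([\om_j,\Xi_t]+iy_j\cdot(\nabla_{x_j}\Xi_t)\big)\phi ,
\]
where
\[
e_1=\Big(\sum_{i\le k}\om_i\,\cM_t^{\otimes k}-i\partial_t(\cM_t^{\otimes k})\Big)\xi_t,\qquad
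e_2=\lambda\Big(\frac{U-U_t}t-(\partial_tU_t)\log t\Big)(\by)\ \Xi_t .
\]
The $H^2$ norm of $\xi_t$ in $y_1,\dots,y_k$ is at most $C(\log t)^C$, uniformly in $N$ and $\bx'$. By Lemma \ref{lm:wave} ii) and (\ref{eq:Veps}), again uniformly in $N$ and $\bx'$,
\[
\|e_1\|_{L^2(\rd\bx_k)}\le Ct^{-2}(\log t)^C,\qquad \|e_2\|_{L^2(\rd\bx_k)}\le Ct^{-1}(\log t)^{-2}.
\]
For $j>k$, the function $\Xi_t$ depends on $x_j$ only through the factor
\[
a(y_j)=\exp\Big(-i\,\frac{\lambda\log t}N\sum_{i\le k}V_\eps(y_i-y_j)\Big),\qquad \|\nabla a\|_\infty+\|\Delta a\|_{H^2}\le\frac{C(\log t)^C}N .
\]
By Lemma \ref{lm:elem} i), the $j$-th term of the sum is $-i(v_j-y_j)\cdot(\nabla_{x_j}\Xi_t)\phi$, up to an error of norm $CN^{-1}t^{-2}(\log t)^C\|\phi\|$. We take the scalar product with $\psi_{N,t}$ and let $v_j-y_j$ act on $\psi_{N,t}$. Summing over $j$, we obtain
\[
\|\cR^*\psi_{N,t}\|\le\frac C{t(\log t)^2}+\frac{C(\log t)^C}t\,\kappa_t(\psi_{N,t}).
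\]
By Proposition \ref{prop:weak}, $\int_T^{2T}\kappa_t(\psi_{N,t})\,\rd t/t\le CT^{-1/12}$. A sum over dyadic intervals completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Let $Q_i$ be the projection onto $\ph_t$ in the $i$-th variable, and let
\[
a_N(t)=\|Q_1\cdots Q_k\,e^{i\vartheta}\psi_{N,t}\| .
\]
The trace norm in i) is at most $2(1-a_N(t)^2)^{1/2}$.

\bigskip

\emph{Step 1. Bounded times.} By (\ref{eq:ES}), $\av{Q_1}\to1$ for every $t$. By (\ref{eq:hier}) and Hardy's inequality, $|\frac{\rd}{\rd t}\av{Q_1}|\le C\|\ph_t\|_{H^1}$. So the convergence is uniform on every interval $[0,T]$. It follows that (\ref{eq:ES}) holds in trace norm, uniformly on $[0,T]$, for marginals of every order.

Let $\vartheta_i$ be the $i$-th term of (\ref{eq:theta}). Then
\[
\|(e^{i\vartheta}-1)\psi_{N,t}\|\le\sum_{i\le k}\big(2\|(1-Q_i)\psi_{N,t}\|+\|\vartheta_iQ_i\psi_{N,t}\|\big).
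\]
With $Y_j=V_{1j}-(V*|\ph_t|^2)(x_1)$ we have $\|Y_jQ_1\|\le C_T$. Expanding the square, we get
\[
\|\vartheta_iQ_i\psi_{N,t}\|^2\le C_T\big(|\av{Q_1Y_2Y_3Q_1}|+N^{-1}\big).
\]
The operator $Q_1Y_2Y_3Q_1$ is bounded, and its expectation in $\ph_t^{\otimes3}$ is zero. Hence $a_N\to1$ uniformly on $[0,T]$.

\bigskip

\emph{Step 2. Large times.} Given $\delta>0$, choose $u$ with $\|u-W\|\le\delta$. For $t\ge1$,
\[
e^{-i\vartheta}\ph_t^{\otimes k}=e^{-i\lambda U(\by)\log t}\prod_{i\le k}e^{i\lambda\Phi_t(y_i)\log t}\ph_t(x_i).
\]
By (\ref{eq:xspace}) and (\ref{eq:Veps}), this function differs from $\Xi_t$ by at most $k\delta+o(1)$ in $L^2(\rd\bx_k)$ as $t\to\infty$, uniformly in $N$ and $\bx'$. Thus $|a_N(t)-\|\Pi_t^*\psi_{N,t}\||\le k\delta+o(1)$. By Proposition \ref{prop:Pi} we can fix $T$ such that
\[
a_N(t)\ge a_N(T)-3k\delta\qquad\text{for all }t\ge T\text{ and all }N .
\]
Together with Step 1, this proves i).

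\bigskip

\emph{Step 3. The densities.} The operators $\gamma^{(k)}_{N,t}$ and $\wt\gamma^{(k)}_{N,t}$ have the same position density, so the first claim of ii) follows from i). For $t\le T$, the claim on the momentum density follows from Step 1.

Now let $t\ge T$, with $T$ and $N$ large. By Step 2 there is a normalized $\phi$ with $\|\psi_{N,t}-\Xi_t\phi\|\le C_k\delta^{1/2}$. By Lemma \ref{lm:wave} ii) we may replace $\Xi_t$ by $(e^{-it\om}\cU)^{\otimes k}\xi_t$, at the price of an error $Ct^{-1}(\log t)^C$. The Fourier transform of the latter function in $\bx_k$ has modulus $\prod_i|\wh{\cU u}(p_i)|$ for every $\bx'$. By (\ref{eq:scatt}), this product is within $k\delta+o(1)$ of $\prod_i|\wh\ph_t(p_i)|$ in $L^2$. Since $\delta$ is arbitrary, ii) follows.

\bigskip

\emph{Step 4. Loss of condensation.} Let $k=1$ and $t=t_N$. By i) and (\ref{eq:xspace}), there are normalized functions $\phi_N$ such that
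\begin{equation}\label{eq:cond}
\big\|\psi_{N,t}-e^{-i\lambda U(\by)\log t}(\cM_tW)(x_1)\,\phi_N(\bx')\big\|\to0 .
\end{equation}
Up to $o(1)$ in trace norm we therefore have $\gamma^{(1)}_{N,t}=\cM_t\gamma'\cM_t^*$, where
\[
\gamma'(y;y')=W(y)\overline{W(y')}\int\rd\bx'\,|\phi_N(\bx')|^2\prod_{j\ge2}e^{-is_Nb(x_j/t)}.
\]
Here $b(z)=V(y-z)-V(y'-z)$ and $s_N=\lambda N^{-1}\log t_N\to\infty$. By the symmetry of $\psi_{N,t}$, (\ref{eq:cond}) also holds with the particles $1$ and $2$ exchanged. So $|\phi_N|^2$ is within $o(1)$, in $L^1$, of a probability density for which $x_2/t$ has the law $|W|^2$ and is independent of the other variables. Hence
\[
|\gamma'(y;y')|\le|W(y)|\,|W(y')|\,\Big(\Big|\int\rd z\,|W(z)|^2e^{-is_Nb(z)}\Big|+o(1)\Big),
\]
with $o(1)$ uniform in $y,y'$. For $y\ne y'$ we have $\nabla b\ne0$ almost everywhere, so the image of $|W|^2\rd z$ under $b$ is absolutely continuous. The integral thus tends to zero by the Riemann--Lebesgue lemma. By dominated convergence, $\gamma'\to0$ in Hilbert--Schmidt norm. This proves iii).
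\end{proof}

\section{Some Technical Results}\label{sec:techn}

We begin with a weighted form of Calder\'on's commutator estimate
\begin{equation}\label{eq:calderon}
\|[\om,a]\|\le C\|\nabla a\|_\infty ,
\end{equation}
which holds for Lipschitz functions $a(x)$; see \cite[Chapter VII]{St} and \cite{FL}.

\begin{lemma}\label{lm:comm}
Let $z\in\bR^3$ and $\wt V=1+|x-z|^{-1}$. For $j=1,2$ let $w_j=b_j\wt V^{s_j}$, where $|s_j|\le1/2$, $s_1+s_2\ge0$, and $0<b_j(x)\le Cb_j(x')(1+|x-x'|)^2$. If $a\in C^1(\bR^3\setminus\{z\})$ and $|\nabla a|\le w_1w_2$, then
\[
|(u_1,[\om,a]u_2)|\le C\|w_1u_1\|\,\|w_2u_2\|\qquad\text{for }u_1,u_2\in C_0^\infty(\bR^3\setminus\{z\}).
\]
\end{lemma}

\begin{proof}
Let $\ell=1/\wt V\simeq\min(1,|x-z|)$. We split $\bR^3\setminus\{z\}$ into Whitney cubes, whose sides are comparable to a small multiple of $\ell$, and we decompose $u_1,u_2$ accordingly. If two cubes touch, they lie in a larger cube on which $w_1,w_2$ are comparable to constants. We extend $a$ from this cube with the same Lipschitz constant and use (\ref{eq:calderon}). Each cube has a bounded number of neighbors, so the sum of these contributions satisfies the claimed bound.

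For the other pairs we have $|x-x'|\ge c\ell_>$, where $\ell_>$ and $\ell_<$ are the larger and the smaller of $\ell(x)$ and $\ell(x')$. Off the diagonal, the kernel of $\om$ is $-(2\pi^2)^{-1}|x-x'|^{-2}K_2(|x-x'|)$, with the Bessel function $K_2$. Its modulus is at most $C|x-x'|^{-4}e^{-|x-x'|/2}$. We can join $x$ to $x'$ by a path of length at most $C|x-x'|$ on which $\ell\ge\ell_<$. This gives
\[
|a(x)-a(x')|\le C|x-x'|\,(1+|x-x'|)^4\,b_1(x)\,b_2(x')\,\ell_<^{-s_1-s_2}.
\]
So this part of the kernel of $w_1^{-1}[\om,a]w_2^{-1}$ is bounded by a multiple of
\[
k(x,x')=\ell_>^{-5/2}\,\ell_<^{-1/2}\,e^{-|x-x'|/4}.
\]
Integrating separately over $\ell(x')\le\ell(x)$ and $\ell(x')>\ell(x)$, we find $\int\rd x'\,k(x,x')\,\ell(x')^{-3/2}\le C\ell(x)^{-3/2}$. The Schur test completes the proof.
\end{proof}

The next lemma describes in which sense $\cM_tu$ solves the free equation. In its statement, $\partial_t$ acts only on $\cM_t$.

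\begin{lemma}\label{lm:wave}
Let $u$ be supported in a compact set $K\subset\bB$, let $\chi\in C_0^\infty(\bB)$ be real, and let $\xi,x\xi\in L^2(\bR^3)$. For $t\ge1$, with constants depending only on $K$ or $\chi$, we have
\begin{itemize}
\item[i)] $|((\om-i\partial_t)\cM_tu,\xi)|\le Ct^{-1}\,\kappa_t(\xi)\,\|u\|_{H^1}$;
\item[ii)] $\|(\om-i\partial_t)\cM_tu\|\le Ct^{-2}\|u\|_{H^2}$ and $\|\cM_tu-e^{-it\om}\cU u\|\le Ct^{-1}\|u\|_{H^2}$;
\item[iii)] $\|(1-t^{-2}\Delta)^{-1/2}\nabla(\chi\cM_t^*\xi)\|\le Ct\,\kappa_t(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use (\ref{eq:comp}) with the constant $L=t$. For $y\in\bB$ let $\sigma=\sqrt{1-y^2}$, and let $p_*=y/\sigma$ be the momentum with velocity $y$. Then
\begin{equation}\label{eq:Mid}
(p-p_*)\cM_tu=-it^{-1}\cM_t\nabla u,\qquad i\partial_t\cM_tu=(A/t+\sigma)\cM_tu .
\end{equation}
Let $q=\chi(y)(p-p_*)\in S(\om)$. The identities
\[
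\om^{-1}(p-p_*)=(v-y)-p_*(\om^{-1}-\sigma),\qquad \om^{-1}-\sigma=-\frac{(v+y)\cdot(v-y)}{\om^{-1}+\sigma}
\]
show that $\om^{-1}q=b\,\chi(y)(v-y)$ for a matrix $b\in S(1)$. Therefore
\begin{equation}\label{eq:qxi}
\|\om^{-1}\Op(q)\xi\|\le C\kappa_t(\xi).
\end{equation}
By (\ref{eq:Mid}) this gives $\|\cM_t\nabla(\chi\cM_t^*\xi)\|_{H^{-1}}\le Ct\kappa_t(\xi)$. For $\wt\chi\in C_0^\infty(\bB)$, multiplication by $\wt\chi(y)e^{it\sigma}$ is bounded on $H^{-1}$, uniformly in $t$. Part iii) follows by scaling.

Now let $\chi=1$ in a neighborhood of $K$. We have
\[
\om-y\cdot p-\sigma=\frac{|p-p_*-y(\om-\sigma^{-1})|^2+\sigma^2(\om-\sigma^{-1})^2}{2\om},\qquad
\om-\sigma^{-1}=\frac{(p+p_*)\cdot(p-p_*)}{\om+\sigma^{-1}}.
\]
Hence $\chi^2(\om-y\cdot p-\sigma)=\sum_{j,l}q_jc_{jl}q_l$, with a real symmetric matrix $c\in S(\om^{-1})$. When we quantize this product, the Poisson brackets cancel by the symmetry of $c$, and the remainder is in $S(\om h^2)\subset t^{-2}S(1)$. Moreover $\Op((1-\chi^2)\om)\cM_tu=O(t^{-2})\|u\|$, by (\ref{eq:comp}) and the disjointness of the supports. With (\ref{eq:Mid}) we arrive at
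\[
(\om-i\partial_t)\cM_tu=-\frac it\sum_{j,l}\Op(q_j)\Op(c_{jl})\,\cM_t\partial_lu+O(t^{-2})\|u\| .
\]
Since $\Op(c_{jl})\,\om$ is bounded, i) follows from (\ref{eq:qxi}). The first bound in ii) follows from $[\Op(q_j),\Op(c_{jl})]=O(t^{-1})$ and a second use of (\ref{eq:Mid}). It implies that $e^{it\om}\cM_tu$ converges, with an error $Ct^{-1}\|u\|_{H^2}$. For $u\in C_0^\infty(\bB)$, the stationary phase formula \cite[Theorem 7.7.5]{Ho} gives $\cM_t^*e^{-it\om}\cU u\to u$, locally uniformly in $\bB$. Since $\cM_t$ and $\cU$ are isometries, the limit is $\cU u$.
\end{proof}

\begin{lemma}\label{lm:elem}
Let $t\ge1$.
\begin{itemize}
\item[i)] If $a$ is the sum of a constant and of a function with integrable Fourier transform, then
\[
\big\|[\om,a(y)]+it^{-1}\,v\cdot(\nabla a)(y)\big\|\le Ct^{-2}\|\Delta a\|_{H^2}.
\]
\item[ii)] If $\chi\in C_0^\infty(\bR^3)$, then $\|(\chi(y)-\chi(v))\xi\|\le C_\chi\,\kappa_t(\xi)$.
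\end{itemize}
\end{lemma}

\begin{proof}
We have $[\om,e^{ik\cdot y}]=(\om(p)-\om(p-k/t))e^{ik\cdot y}$, and the Hessian of $\om$ is bounded by one. Since $\int k^2|\wh a|\le C\|\Delta a\|_{H^2}$, this proves i). For ii), Duhamel's formula gives
\[
\|(e^{ik\cdot y}-e^{ik\cdot v})\xi\|\le\sup_{0\le s\le1}\big\|k\cdot\big(y-v(p+sk/t)\big)\xi\big\|\le(|k|+k^2)\,\kappa_t(\xi).
\]
We integrate this against $|\wh\chi(k)|$.
\end{proof}

Finally, since we allow an arbitrarily strong repulsion, we verify the statement on the domain of $H_N$ which was used in Section \ref{sec:apriori}.

\begin{lemma}\label{lm:domain}
For all $\lambda\ge0$ and all $N$, the operator $H_N$ is self-adjoint on $H^1(\bR^{3N})$.
\end{lemma}

\begin{proof}
The operator $\om-1$ annihilates constants, and its kernel is negative off the diagonal. As in \cite{CC}, this implies $2\,\text{Re}\,\overline u\,(\om-1)u\ge(\om-1)|u|^2$ for Schwartz functions $u$. Moreover $(\om-1)V=4\pi(\om+1)^{-1}\delta\ge0$. Hence $\text{Re}\,(Vu,\om u)\ge0$. It follows that $\|H_N\psi\|\ge\|\sum_j\om_j\psi\|$ for all $\psi\in H^1$ and all $\lambda\ge0$. By Hardy's inequality, the interaction is bounded relative to $\sum_j\om_j$. For fixed $N$, the Kato--Rellich theorem therefore allows us to increase $\lambda$ from zero in steps of a fixed size.
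\end{proof}

\end{document}
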